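\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bC{\mathbf C}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\fa{\mathfrak a}
\def\al{\alpha}
\def\de{\delta}
\def\ep{\epsilon}
\def\om{\omega}
\def\si{\sigma}
\def\La{\Lambda}
\def\nd{\textnormal{d}}
\def\lra{\longrightarrow}
\def\wh#1{\widehat{#1}}

\begin{document}

\title{Normal Crossings Varieties and\\ Symplectic Structures on Six-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent
We show that every closed simply connected spin six-manifold with torsion-free homology
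admits a symplectic structure after three topological blowups.
It then admits infinitely many, with unbounded Chern numbers.
This follows from a sufficient condition, in terms of the cup product and the Pontryagin class,
for a given six-manifold to be symplectic.
The symplectic structures are obtained by smoothing normal crossings symplectic varieties
assembled from two projective spaces and a chain of blown-up ruled threefolds.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\noindent
The simplest normal crossings (NC) symplectic varieties are the unions
\begin{equation}\label{chain_e}
X_0\cup_D X_1\cup_D\ldots\cup_D X_l
\end{equation}
of symplectic manifolds in which consecutive components meet along disjoint copies
of a smooth symplectic divisor~$D$.
If the two normal bundles of each copy are dual, then \eqref{chain_e} can be smoothed
to a symplectic manifold, called the \textsf{symplectic sum} of its components \cite{Gf,MW}.
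Gromov's question \cite[p343]{Gr} on singular symplectic varieties and their smoothings
led Tehrani, McLean, and Zinger to a general theory of NC symplectic varieties \cite{TMZ1,TMZ2}.
One of the purposes of this theory, as described in~\cite{TMZ3}, is to produce new symplectic manifolds.\\

\noindent
The main problem behind such constructions is to decide which closed manifolds are symplectic.
A closed symplectic $2n$-manifold is almost complex and has a degree~2 cohomology class
with nonzero $n$-th power.
There are further obstructions in dimension~4.
For example, no blowup of the connected sum of three copies of $S^2\times S^2$
is symplectic~\cite{Ta}.
No further obstruction is known in higher dimensions; see~\cite{Gh} for a recent discussion.
In dimension~6, one can prescribe the fundamental group~\cite{Gf} or the Chern numbers~\cite{Ha}
of a symplectic manifold, but this is far from prescribing the manifold.
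The closest result to ours is due to Eliashberg and Murphy~\cite{EM}.
It implies that $M\#\P^3$ has a symplectic form with one conical singularity
for every closed almost complex six-manifold~$M$.
The link of this singularity is overtwisted and so cannot be filled.
We prove that\\

\begin{minipage}{4.6in}
{\it $M\#\P^3\#\P^3\#\P^3$ admits a symplectic structure for every closed simply connected
spin six-manifold~$M$ with torsion-free homology};\\
\end{minipage}

\noindent
see Theorem~\ref{blowup_thm}.
Since complex conjugation reverses the orientation of the complex projective space~$\P^3$,
this connected sum is the topological blowup of~$M$ at three points.
The number of blowups does not depend on~$M$, and the third Betti number is unchanged.\\

\noindent
Theorem~\ref{blowup_thm} is deduced from Theorem~\ref{main_thm},
an existence criterion which involves no modification of the manifold.
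This criterion also shows that a fixed six-manifold, such as the blowup of~$\P^3$ at two points,
can carry symplectic structures with $c_1^3$ and $c_1c_2$ unbounded.
The inequivalent structures of~\cite{Ru}, in contrast, have the same Chern numbers.
The criterion further implies that every simply connected rational homotopy type of dimension~6
with $b_2\ge2$ that satisfies the Hodge index inequality contains a symplectic manifold.
This is a case of a realization problem raised in~\cite{TO}; see also~\cite{Mi}.
We do not settle the existence problem for all six-manifolds;
the limits of the method are explained at the end of Section~\ref{eg_subs}.\\

\noindent
We take $D$ in~\eqref{chain_e} to be a surface of large even degree in~$\P^3$
and the two end components to be~$\P^3$.
The other components are $S^2$-bundles over~$D$ blown up along surfaces $C_i\subset D$.
Most of the~$C_i$ are Lagrangian spheres that have been given small positive areas.
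Unlike algebraic curves, they can generate all of $H^2(D;\Z)$.
This removes the third homology that the smoothing would otherwise create.
The linear relations between the~$C_i$ become degree~2 classes of the smoothing,
and their cup products are linear in the numbers $C_i\cdot C_j$.
These numbers can be adjusted freely enough to obtain the manifold we want.\\

\noindent
Several of the ingredients are borrowed.
Six-manifolds are built from paths of symplectic forms on a four-manifold in \cite{Mc,To},
and the role of blowups along such paths is described in~\cite{GS}.
Lagrangian surfaces are made symplectic by a perturbation in~\cite{Gf}.
Third homology is traded for second homology in~\cite{STY},
and symplectic Calabi-Yau manifolds with $b_3=0$ appear in~\cite{FP}.
Blowups along many curves in the double locus, combined with a twisted gluing,
are used in~\cite{HS} to construct non-K\"ahler complex threefolds.\\

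\noindent
Section~\ref{prelim_sec} recalls Wall's classification and provides the surfaces~$C_i$.
We describe our NC varieties by lattice data in Section~\ref{alg_subs}
and construct and smooth them in Section~\ref{symp_subs}.
The existence theorems are stated in Section~\ref{main_subs} and illustrated in Section~\ref{eg_subs}.
Section~\ref{pf_sec} proves Theorem~\ref{main_thm} by finding lattice data with prescribed invariants.

\section{Six-manifolds and surfaces in $\P^3$}
\label{prelim_sec}

\noindent
Cohomology is taken with integer coefficients unless indicated otherwise.
We identify top-degree classes with integers and oriented submanifolds with their Poincar\'e duals.
For $m\in\Z^+$, let $[m]=\{1,\ldots,m\}$.

\subsection{Notation and definitions}
\label{dfn_subs}

\noindent
A \textsf{cubic form} on a finitely generated free abelian group~$L$ is a function
$F(\al)=F(\al,\al,\al)$ arising from a symmetric trilinear map $L^3\lra\Z$.

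\begin{dfn}\label{Wall_dfn}
A \textsf{Wall manifold} is a smooth closed oriented simply connected spin six-manifold
with torsion-free homology.
\end{dfn}

\noindent
For such a manifold~$M$ and $\al\in H^2(M)$, let $F_M(\al)=\al^3$ and $p_M(\al)=p_1(M)\al$.

\begin{thm}[\cite{Wa}]\label{Wall_thm}
A cubic form~$F$ and a linear form~$p$ on~$L$ are the forms $F_M$ and~$p_M$
of a Wall manifold~$M$ if and only if
\begin{equation}\label{Wall_e}
p(\al)\equiv4F(\al)\mod24\qquad\forall~\al\in L.
\end{equation}
In this case, $b_3(M)$ can be any nonnegative even number.
If $M$ and~$M'$ are Wall manifolds with the same~$b_3$, every isomorphism
$H^2(M')\lra H^2(M)$ preserving the two forms is induced by
an orientation-preserving diffeomorphism.
\end{thm}

\noindent
Let $d\ge8$ be even and $D\subset\P^3$ be a smooth surface of degree~$d$.
We denote by~$h$ the hyperplane class of~$\P^3$ and its restriction to~$D$
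and by~$\om$ the restriction of the Fubini-Study form in this class.
The surface~$D$ is simply connected and $c_1(D)=(4-d)h$.
The lattice $\La=H^2(D)$ is thus even and unimodular.
Its signature is negative, and its rank and positive index are
$$r=d^3-4d^2+6d-2 \qquad\hbox{and}\qquad b^+=2\binom{d-1}{3}+1.$$
It follows that $\La$ is the orthogonal sum of a negative definite lattice and
$b^+$~hyperbolic planes
$$U_j=\Z e_j\oplus\Z f_j, \qquad e_j^2=f_j^2=0,\quad e_j\cdot f_j=1,\qquad 0\le j<b^+.$$
The class~$h$ is primitive, and all primitive vectors of~$\La$ with the same square are
related by isometries. We can therefore assume that
$$h=e_0+(d/2)f_0.$$

\subsection{Curve classes}
\label{curves_subs}

\noindent
We fix a prime number~$k_*$ with $(d-4)/2<k_*<d-4$.

\begin{dfn}\label{type_dfn}
A class $C\in\La$ is of \textsf{degree}~$k$ and \textsf{genus}~$g$ if
$$h\cdot C=k \qquad\hbox{and}\qquad C^2=2g-2-(d-4)k.$$
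It is \textsf{admissible} if its image in $\La/\Z h$ is primitive and either
$k\in\{0,1\}$ and $g=0$, or $k=k_*$ and $0\le 2g\le k_*-3$.
\end{dfn}

\begin{lmm}\label{curves_lmm}
An admissible class of degree~$k$ and genus~$g$ is represented by a connected embedded surface
of genus~$g$ in~$(D,\om)$ which is Lagrangian if $k=0$ and symplectic if $k>0$.
\end{lmm}

\begin{proof}
(1) We first show that admissible classes of the same degree and genus are related by
a symplectomorphism of~$(D,\om)$.
Let $V=h^{\perp}\subset\La$.
Orthogonal projection identifies $\La/\Z h$ with the dual lattice~$V^*$,
and the degree modulo~$d$ identifies $V^*/V$ with $\Z/d\Z$.
The two classes thus give primitive vectors of~$V^*$ with the same square and
the same image in~$V^*/V$.
Since $V$ is even and contains two orthogonal hyperbolic planes, such vectors are related
by a product of Eichler transvections; see \cite[Proposition~3.3]{GHS}.
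These transvections act trivially on~$V^*/V$ and have trivial real spinor norm.
In particular, they extend to isometries of~$\La$ fixing~$h$.
By \cite{Eb,Be}, every isometry of~$\La$ that fixes~$h$ and has trivial real spinor norm
is the monodromy of a loop of smooth surfaces of degree~$d$.
By Moser's theorem, it is induced by a symplectomorphism.\\

\noindent
(2) It remains to find one admissible class with the required representative for each pair $(k,g)$.
By Moser's theorem, we can do so on any smooth surface of degree~$d$.
For $k=0$, we take a vanishing cycle of an $A_2$-singularity.
It is a Lagrangian sphere meeting another vanishing cycle once
and so is primitive in~$V^*$.\\

\noindent
For $k>0$, choose a smooth connected curve $C\subset\P^3$ of degree~$k$ and genus~$g$
and a line~$\ell$ disjoint from~$C$.
Since $C$ is cut out as a scheme by forms of degree~$k$, the ideal sheaf of $C\sqcup\ell$
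twisted by~$d$ is globally generated.
A general surface of degree~$d$ containing $C\sqcup\ell$ is smooth away from this curve
by Bertini's theorem.
It is smooth along it because a general section of a globally generated rank~2 bundle
on a curve has no zeros.
Suppose $C=jC'+ih$ on this surface, with $j$ prime.
Intersecting with~$\ell$, we find that $j$ divides~$i$ and thus~$C$.
Therefore, $j=k=k_*$ and $k_*^2$ divides $2g-2-(d-4)k_*$.
This forces $g=1$ and $k_*|(d-4)$, contrary to the choice of~$k_*$.
\end{proof}

\section{Chains of ruled threefolds}
\label{chain_sec}

\noindent
Our NC varieties are determined by ordered collections of classes in~$\La$.
We first attach a cubic form and a linear form to such a collection by explicit formulas.
We then show that a positivity condition makes them the invariants of a symplectic Wall manifold.

\subsection{Algebraic perspective}
\label{alg_subs}

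\begin{dfn}\label{chain_dfn}
A \textsf{chain} is a tuple $\bC=(C_i)_{i\in[m]}$ of elements of~$\La$ such that
$h,C_1,\ldots,C_m$ generate~$\La$ and $C_1+\ldots+C_m=2dh$.
\end{dfn}

\noindent
For a chain~$\bC$, let $k_i=h\cdot C_i$ and $G_{ij}=C_i\cdot C_j$. Define
\begin{gather*}
\cK(\bC)=\Big\{(x,x',\tau_1,\ldots,\tau_m)\in\Z^{m+2}\!:\sum_{i=1}^m\tau_iC_i=(x-x')h\Big\},\\
L(\bC)=\cK(\bC)\big/\Z(d,-d,1,\ldots,1),\qquad H_{\bC}=[1,1,0,\ldots,0]\in L(\bC).
\end{gather*}
We use the following functions on~$\cK(\bC)$:
\begin{align}
\label{F_e}
F_{\bC}&=x^3+x'^3+\sum_i\big((dk_i+G_{ii})\tau_i^3-3xk_i\tau_i^2\big)
+\sum_{j<i}G_{ij}\big(3\tau_i^2\tau_j-\tau_i^3\big),\\
\label{p_e}
p_{\bC}&=4x+4x'+\sum_i\big((dk_i+G_{ii})\tau_i-3xk_i\big)
+\sum_{j<i}G_{ij}\big(3\tau_j-\tau_i\big),\\
\label{a_e}
\fa_i&=(x-d\tau_i)k_i+\sum_{j=1}^{i-1}G_{ij}(\tau_i-\tau_j),\qquad i\in[m].
\end{align}
By~\eqref{F_e} and~\eqref{p_e},
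\begin{equation}\label{Hess_e}
F_{\bC}(H_{\bC},\cdot,\cdot)=x^2+x'^2-\sum_ik_i\tau_i^2,\qquad p_{\bC}(H_{\bC})=8-6d^2.
\end{equation}

\begin{lmm}\label{cong_lmm}
For every chain~$\bC$, the functions $F_{\bC}$ and~$p_{\bC}$ satisfy~\eqref{Wall_e}.
\end{lmm}

\begin{proof}
Let $z=x-x'$. The relations $\sum C_i=2dh$ and $\sum\tau_iC_i=zh$ give
\begin{gather*}
\sum_ik_i=2d^2,\qquad \sum_ik_i\tau_i=dz,\\
\sum_{j<i}G_{ij}(\tau_i+\tau_j)=2d^2z-\sum_iG_{ii}\tau_i,\qquad
2\sum_{j<i}G_{ij}\tau_i\tau_j=dz^2-\sum_iG_{ii}\tau_i^2.
\end{gather*}
For every integer~$t$, $4t^3\equiv4t$ and $12t^2\equiv12t$ modulo~24.
Since $d$ is even, it follows that
\begin{align*}
4F_{\bC}-p_{\bC}
&\equiv3\Big(\sum_i(dk_i+G_{ii})\tau_i+\sum_{j<i}G_{ij}(4\tau_i\tau_j-\tau_i-\tau_j)\Big)\\
&=3\Big(dz(2z-d)+2\sum_iG_{ii}(\tau_i-\tau_i^2)\Big)\mod24.
\end{align*}
Both terms in the last parentheses are divisible by~8, because $d$ and~$G_{ii}$ are even.
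\end{proof}

\begin{dfn}\label{pos_dfn}
A chain~$\bC$ is \textsf{positive} if every $C_i$ is admissible and there is
a point of $\cK(\bC)\otimes\R$ at which
$$\tau_1>\ldots>\tau_m \qquad\hbox{and}\qquad \fa_i>0\quad\hbox{whenever}~~k_i=0.$$
\end{dfn}

\subsection{Symplectic perspective}
\label{symp_subs}

\noindent
We use two standard constructions.
Suppose $\om_s=\om_0-s\kappa$, with $s$ in a closed interval, are symplectic forms on~$D$
and $[\kappa]=\cN\in\La$.
Let $\theta$ be a connection form with $\nd\theta=-\kappa$ on an $\R/\Z$-bundle over~$D$.
The form $\om_s+\nd s\wedge\theta$ on the product of this bundle with the interval is symplectic.
Collapsing the circles at both ends as in~\cite{Le}, we obtain a symplectic $S^2$-bundle over~$D$,
which we call the \textsf{ruled piece} of the path~$\om_s$.
It has disjoint \textsf{upper} and \textsf{lower} sections, which carry the forms~$\om_s$
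for the largest and smallest values of~$s$.
The first Chern classes of their normal bundles are $-\cN$ and~$\cN$, respectively.\\

\noindent
Suppose $C$ is a symplectic surface in the lower section $(D,\om')$.
By the Symplectic Neighborhood Theorem, applied to $C\subset D$ and then to~$D$,
a neighborhood of~$C$ is a standard neighborhood of the zero section in
a sum of two Hermitian line bundles, with $D$ corresponding to the first summand.
The blowup along~$C$ of a small size~$\de$ is the symplectic cut at the level~$\de$
of the diagonal circle action.
Near~$C$, we have $\om'=\om'|_C+\nd(\rho\vartheta)$, where $\rho$ is the moment map
and $\vartheta$ is the connection form of the first summand.
Let $\chi$ be a cutoff function equal to~1 near~0.
The substitution $\rho\lra\rho+\de\chi(\rho)$ identifies the proper transform of~$D$ with
\begin{equation}\label{blowup_e}
\big(D,\om'+\de\,\nd(\chi(\rho)\vartheta)\big).
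\end{equation}
This form represents $[\om']-\de C$.
The first Chern class of the normal bundle of the proper transform is $\cN-C$.

\begin{prp}\label{smooth_prp}
Let $\bC$ be a positive chain and $g_i$ be the genus of~$C_i$.
There exist a symplectic Wall manifold~$X$ and an identification $H^2(X)=L(\bC)$ such that
$$F_X=F_{\bC},\quad p_X=p_{\bC},\quad c_1(X)=(4-d)H_{\bC},\quad b_3(X)=2(g_1+\ldots+g_m).$$
\end{prp}

\begin{proof}
(1) We first construct an NC variety.
Represent each~$C_i$ by a surface as in Lemma~\ref{curves_lmm}; these surfaces may intersect.
Let $(x,x',\tau)$ be a point as in Definition~\ref{pos_dfn},
$\tau_0=\tau_1+1$, and $\tau_{m+1}=\tau_m-1$. Define
$$\cN_i=dh-\sum_{j=1}^iC_j,\qquad
\gamma_i=(x-d\tau_i)h-\sum_{j=1}^{i-1}(\tau_j-\tau_i)C_j\in H^2(D;\R).$$
Thus, $\cN_0=dh$, $\cN_m=-dh$, the classes $\gamma_0$ and~$\gamma_{m+1}$ are multiples of~$h$, and
\begin{equation}\label{gamma_e}
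\gamma_i=\gamma_{i-1}+(\tau_{i-1}-\tau_i)\cN_{i-1}~~\forall\,i\in[m+1],\qquad
\gamma_i\cdot C_i=\fa_i~~\forall\,i\in[m].
\end{equation}
Choose closed 2-forms~$\kappa_i$ representing~$\gamma_i$, with $\kappa_0$ and~$\kappa_{m+1}$
multiples of~$\om$.
If $k_i=0$, then $\fa_i>0$; after adding an exact form,
we can assume that $\kappa_i|_{C_i}$ is a positive area form.
Let $\cU$ be a convex $C^0$-open neighborhood of~$\om$ consisting of nondegenerate forms.
Fix $\ep>0$ so small that all forms
$$\om_i=\om+\ep\kappa_i,\qquad 0\le i\le m+1,$$
lie in~$\cU$ and $C_i$ is $\om_i$-symplectic for every $i\in[m]$.
For $k_i=0$, the last condition holds because $\om|_{C_i}=0$.\\

\noindent
Let $\om_0'=\om_0$ and $\de_0=0$.
Suppose $i\in[m]$ and we have a form $\om_{i-1}'\in\cU$ representing
$[\om_{i-1}]+\de_{i-1}\cN_{i-1}$, with $0\le\de_{i-1}<\ep(\tau_{i-1}-\tau_i)$.
Consider the affine path of forms equal to $\om_{i-1}'$ at $s=\ep\tau_{i-1}-\de_{i-1}$
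and to~$\om_i$ at $s=\ep\tau_i$.
By~\eqref{gamma_e}, its derivative represents~$-\cN_{i-1}$.
Extend this path to $s=\ep\tau_i-\de_i$, and let $X_i$ be the blowup of size~$\de_i$
of its ruled piece along the copy of~$C_i$ in the lower section.
This is defined for all small $\de_i>0$, because these ruled pieces vary smoothly
with $\de_i\ge0$ and so contain standard neighborhoods of~$C_i$ of a uniform size.
By~\eqref{blowup_e}, the form~$\om_i'$ on the proper transform of the lower section
represents $[\om_i]+\de_i\cN_i$ and tends to~$\om_i$ as $\de_i\lra0$.
We fix~$\de_i$ small enough to continue the induction.\\

\noindent
Let $X_{m+1}$ be the ruled piece of the analogous path from~$\om_m'$ to~$\om_{m+1}$,
with no extension or blowup.
Let $X_0$ and~$X_{m+2}$ be copies of~$\P^3$, scaled to induce $\om_0$ and~$\om_{m+1}$ on~$D$.
Consecutive components induce the same form on their common copy of~$D$,
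and the two normal bundles are dual.
Let $X$ be the symplectic sum of $X_0,\ldots,X_{m+2}$.\\

\noindent
(2) Summing with a ruled piece does not change the smooth type of a pair.
The sum~$Y$ of $X_0,\ldots,X_{m+1}$ is thus obtained from~$\P^3$ by successively blowing up
the surfaces $C_1,\ldots,C_m$ in the proper transforms of~$D$,
and $X$ is the sum of $Y$ and~$\P^3$ along~$D$.
The fundamental groups of $Y-D$ and $\P^3-D$ are normally generated by a meridian of~$D$.
A fiber of the last exceptional divisor meets~$D$ once, and so $X$ is simply connected.
The group~$H^3(Y)$ is free of rank $2\sum g_i$.
The group~$H^2(Y)$ is freely generated by~$h$ and the exceptional classes~$E_i$, with
$$E_i|_D=C_i,\qquad D=dh-E_1-\ldots-E_m.$$
By Definition~\ref{chain_dfn}, the restriction $H^2(Y)\lra\La$ is onto.
Let $X_{\emptyset}=Y\cup_D\P^3$.
By the Mayer-Vietoris sequence, $H^3(X_{\emptyset})=H^3(Y)$ and
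$H^2(X_{\emptyset})=\cK(\bC)$, with $(x,x',\tau)$ corresponding to the pair
$(xh-\sum\tau_iE_i,x'h)$.\\

\noindent
The collapsing map $q\!:X\lra X_{\emptyset}$ has circle fibers over~$D$ and is bijective elsewhere.
It gives an exact sequence
$$\ldots\lra H^{j-2}(D)\lra H^j(X_{\emptyset})\stackrel{q^*}{\lra}H^j(X)\lra H^{j-1}(D)\lra\ldots,$$
in which the first map is given by the two Gysin homomorphisms with opposite signs.
Thus, $H^2(X)=L(\bC)$.
The Gysin homomorphism $\La\lra H^4(Y)$ is dual to a surjection and so is injective.
It follows that $H^3(X)=H^3(Y)$ is free.
Since $X$ is simply connected, all of its homology is torsion-free.\\

\noindent
(3) If $E$ is the exceptional divisor of the blowup of a symplectic six-manifold along
a surface~$C$ with normal bundle of degree~$\nu$, then
$$(\al-\tau E)^3=\al^3-3\tau^2\al\cdot C+\nu\tau^3,\qquad
p_1\cdot(\al-\tau E)=p_1\cdot\al-3\al\cdot C+\nu\tau$$
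for every degree~2 class~$\al$ on the original manifold; see~\cite{GP} for the Chern classes.
In the $i$-th blowup,
$$\al\cdot C_i=xk_i-\sum_{j<i}G_{ij}\tau_j,\qquad \nu=dk_i+G_{ii}-\sum_{j<i}G_{ij}.$$
The sums of the contributions of $Y$ and~$\P^3$ are thus \eqref{F_e} and~\eqref{p_e}.
Since $q_*[X]=[Y]+[\P^3]$, this shows that $F_X=F_{\bC}$.\\

\noindent
The tangent bundle of a symplectic sum is the pullback of a bundle on the NC variety
which restricts to the logarithmic tangent bundles of the components; see \cite[Section~4]{TMZ3}.
For $Y$ and~$\P^3$, the Pontryagin classes of the latter are $p_1-D^2$.
The two terms~$D^2$ contribute opposite amounts to~$p_X$, and so $p_X=p_{\bC}$.
The first Chern class of the logarithmic tangent bundle is $(4-d)h$ on the two copies of~$\P^3$
and is the pullback of $c_1(D)=(4-d)h$ on $X_1,\ldots,X_{m+1}$.
Therefore, $c_1(X)=(4-d)H_{\bC}$. In particular, $X$ is spin.
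\end{proof}

\section{Symplectic structures on Wall manifolds}
\label{main_sec}

\noindent
By~\eqref{Hess_e}, the manifolds of Proposition~\ref{smooth_prp} have a distinguished class~$H$
for which the quadratic form $H\al^2$ has a special shape.
Theorem~\ref{main_thm} says that, for large~$d$ and under a size condition on this quadratic form,
the rest of the cup product, the rest of the Pontryagin class, and~$b_3$ can be arbitrary.

\subsection{Existence theorems}
\label{main_subs}

\begin{dfn}\label{pol_dfn}
Let $M$ be a Wall manifold. A class $H\in H^2(M)$ is a \textsf{$(d,n)$-polarization}
if $p_M(H)=8-6d^2$ and there exist an integer~$N$ and homomorphisms
$x,x',\eta,\si_1,\ldots,\si_n\!:H^2(M)\lra\Z$ such that
\begin{enumerate}[label=(P\arabic*),leftmargin=*]

\item $x(H)=x'(H)=1$, $\eta(H)=\si_i(H)=0$, and $\eta$ is onto;

\item $\si_1+\ldots+\si_n=d(x-x')$;

\item\label{Hess_it} the quadratic form $\al\lra H\al^2$ equals
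$x^2+x'^2-\si_1^2-\ldots-\si_n^2-N\eta^2$;

\item $N\ge d^5$ if $b_2(M)\ge3$ and $N\ge d^7$ if $b_2(M)=2$.

\end{enumerate}
\end{dfn}

\begin{thm}\label{main_thm}
For all integers $b\ge2$ and $g,n\ge0$, there exists $d_0$ with the following property.
If $M$ is a Wall manifold with $b_2(M)=b$ and $b_3(M)=2g$, $d\ge d_0$ is even,
and $H\in H^2(M)$ is a $(d,n)$-polarization, then
$M$ admits a symplectic form which induces its orientation and has $c_1=(4-d)H$.
\end{thm}

\noindent
This theorem is proved in Section~\ref{pf_sec}.
It is essential below that $d_0$ does not depend on the forms $F_M$ and~$p_M$ or on~$H$.

\begin{thm}\label{blowup_thm}
Let $M$ be a Wall manifold.
For every sufficiently large~$d$ divisible by~4, the manifold $M\#\P^3\#\P^3\#\P^3$
admits a symplectic form which induces its orientation and has
$$c_1^3=-2(d-4)^3,\qquad c_1c_2=24-4(d-1)(d-2)(d-3).$$
\end{thm}

\begin{proof}
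Let $h_1,h_2,h_3$ be the hyperplane classes of the three summands and $d=4s$. Define
$$H=(1+48s^3)h_1+(1-48s^3)h_2-24s^2h_3,\qquad u=3sh_1-3sh_2-h_3.$$
A direct computation gives
$$H^3=2,\qquad p_1H=4(2-24s^2)=8-6d^2,\qquad H^2u=0,\qquad Hu^2=-6s^2.$$
The first identity is the classical representation of~2 as a sum of three cubes,
due to Werebrusov; see~\cite{Mo}.
The coefficients of
$$H-24s^2u=(1-24s^3)h_1+(1+24s^3)h_2$$
are coprime. The pair $H,u$ thus extends to a basis $H,u,v$ for the span of $h_1,h_2,h_3$.
Since $H^2h_1$ is odd, so is~$H^2v$.
By adding multiples of $H$ and~$u$ to~$v$ and possibly changing the sign of~$u$,
we can assume that
$$H^2v=1 \qquad\hbox{and}\qquad 0\le\beta\le3s^2,\quad\hbox{where}~~\beta=Huv.$$
Let $\gamma=Hv^2$. Computing the determinant of the form~$H\al^2$ in the two bases, we find that
$$-12s^2\gamma-2\beta^2+6s^2=24s^2(2304s^6-1).$$
Thus, $-\gamma\ge4608s^6-3$.\\

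\noindent
Let $\zeta,\xi,\eta$ be the coordinates dual to $H,u,v$, extended by zero over~$H^2(M)$.
With $x=\zeta+\eta$ and $x'=\zeta$,
$$x^2+x'^2-H\al^2=6s^2\xi^2-2\beta\xi\eta+(1-\gamma)\eta^2.$$
Write $\beta=a_1^2+\ldots+a_4^2$ and $3s^2-\beta=a_1'^2+\ldots+a_4'^2$ with $a_j,a_j'\in\Z$.
We take $\si_1,\ldots,\si_{21}$ to be
$$d\eta \qquad\hbox{and}\qquad
a_j\xi,~~-a_j\eta,~~a_j(\eta-\xi),~~a_j'\xi,~~-a_j'\xi\quad\hbox{with}~~j\in[4].$$
Their sum is $d(x-x')$, and \ref{Hess_it} holds with $N=1-\gamma-2\beta-d^2\ge d^5$.
Thus, $H$ is a $(d,21)$-polarization.
Theorem~\ref{main_thm} applies for all large~$s$.
The Chern numbers follow from $c_1=(4-d)H$ and $2c_2=c_1^2-p_1$.
\end{proof}

\begin{crl}\label{rational_crl}
Let $M$ be a closed simply connected six-manifold with $b_2(M)\ge2$.
Suppose there is a class $H\in H^2(M;\R)$ such that $H^3>0$ and $H\al^2<0$
for every nonzero $\al\in H^2(M;\R)$ with $H^2\al=0$.
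Then $M$ has the rational homotopy type of a closed simply connected symplectic manifold.
\end{crl}

\begin{proof}
The condition on~$H$ is open, and so we can assume that $H$ is rational.
Let $b=b_2(M)$ and $F(\al)=2\al^3/H^3$.
Fix an even $d\ge d_0$, with $d_0$ as in Theorem~\ref{main_thm} for $2g=b_3(M)$ and $n=8(b-2)$.
Choose a rational basis $\al_1,\ldots,\al_{b-1}$ for the kernel of~$H^2$
which diagonalizes~$H\al^2$.
After scaling it, the numbers $F(H,\al_i,\al_i)$ and $F(\al_i,\al_j,\al_k)$ are integers
divisible by~6 and $F(H,\al_1,\al_1)\le-d^7$.
Let $L$ be the lattice with basis $H,\al_1,\ldots,\al_{b-1}$ and
$\zeta,\eta,\xi_2,\ldots,\xi_{b-1}$ be the dual coordinates.
The forms $F$ and $p=(8-6d^2)\zeta$ satisfy~\eqref{Wall_e}.
They thus belong to a Wall manifold~$M'$ with $b_3(M')=b_3(M)$.\\

\noindent
Take $x=x'=\zeta$. For each $i\ge2$, write $-F(H,\al_i,\al_i)/2$ as a sum of four squares~$a^2$
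and include the eight forms~$\pm a\xi_i$ among the~$\si$'s.
This shows that $H$ is a $(d,n)$-polarization, and so $M'$ is symplectic.
The rational cohomology rings of $M$ and~$M'$ are isomorphic.
Both manifolds are formal by~\cite{NM} and thus have the same rational homotopy type.
\end{proof}

\subsection{Examples}
\label{eg_subs}

\begin{eg}\label{P3_eg}
For $M=S^6$, the manifold of Theorem~\ref{blowup_thm} underlies the blowup of~$\P^3$ at two points.
This rational threefold therefore carries symplectic forms with $c_1^3$ and $c_1c_2$
arbitrarily negative and $c_1$ divisible by arbitrarily large integers.
For a K\"ahler threefold, $c_1c_2=24\chi(\mathcal O)$ is bounded in terms of the Betti numbers.
For large~$d$, these forms are thus not deformation equivalent to K\"ahler forms.
The same holds for every~$M$.
\end{eg}

\begin{eg}\label{b3_eg}
Let $Z$ be a simply connected projective threefold with $b_2(Z)\ge2$.
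By~\cite{Wa}, $Z$ is the connected sum of copies of $S^3\times S^3$ and a manifold with $b_3=0$.
By the Hodge index theorem and Corollary~\ref{rational_crl},
every manifold obtained by changing the number of these copies, in particular by removing all of them,
has the rational homotopy type of a symplectic manifold.
\end{eg}

\noindent
Some modification of~$M$ is needed in Theorem~\ref{blowup_thm}, since $F_M$ may vanish.
We do not know whether one or two blowups suffice.
By~\eqref{Hess_e}, every manifold provided by Proposition~\ref{smooth_prp} has a class~$H$
with $H^3=2$ such that the form~$H\al^2$ has only one positive direction.
Our construction therefore cannot reach every Wall manifold with $F_M\neq0$.

\section{Proof of Theorem~\ref{main_thm}}
\label{pf_sec}

\noindent
Let $L=H^2(M)$. By Theorem~\ref{Wall_thm} and Proposition~\ref{smooth_prp},
it is enough to find a positive chain~$\bC$ of total genus~$g$ and an isomorphism $L\lra L(\bC)$
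taking $(H,F_M,p_M)$ to $(H_{\bC},F_{\bC},p_{\bC})$.
We first choose the functions~$\tau_i$ on~$L$.
We then find some chain with these linear relations and correct it by adding isotropic classes.
Throughout, $d$ is large and the constants in $O(\cdot)$ depend only on $b,g,n$.\\

\noindent
Let $T=\textnormal{Hom}(L/\Z H,\Z)$. Fix $y_0\in L$ with $\eta(y_0)=1$ and
a basis $\eta,\xi_1,\ldots,\xi_{b-2}$ for~$T$ with $\xi_l(y_0)=0$.
For $\tau\in T$, we call $\tau(y_0)$ the \textsf{height} of~$\tau$ and set
$\wh\tau=(1,\tau)\in\Z\oplus T$.
A \textsf{frame} is a set of $b$~elements $\tau\in T$ such that the vectors~$\wh\tau$
form a basis for $\Z\oplus T$.
A \textsf{box} is a translate of $\{0,1,2,3\}^{b-1}\subset T$.

\begin{lmm}\label{box_lmm}
Let $B\subset T$ be a box. As $w$ ranges over the functions $B\lra\Z$ with
$\sum w_{\tau}\wh\tau=0$,
\begin{enumerate}[label=(\arabic*),leftmargin=*]

\item\label{quad_it} the sum $\sum w_{\tau}\tau^2$ takes every value $2\phi\psi$ with $\phi,\psi\in T$;

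\item\label{cub_it} the sum $\sum w_{\tau}\tau^3$ takes as a value every cubic form on $L/\Z H$
all of whose values are divisible by~6.

\end{enumerate}
\end{lmm}

\begin{proof}
A fourth difference in a coordinate direction annihilates $1,\tau,\tau^2,\tau^3$,
and its two end coefficients are~1.
By subtracting such differences, we can move the support of any finitely supported
function $T\lra\Z$ into~$B$ without changing the four sums.
We can therefore ignore the condition on the support.
The function $[\phi+\psi]-[\phi]-[\psi]+[0]$ gives the sums $2\phi\psi$ and
$\Delta(\phi,\psi)=3\phi\psi(\phi+\psi)$. This proves~\ref{quad_it}.\\

\noindent
In coordinates~$t_i$, a form as in~\ref{cub_it} is an integer combination of
$6t_i^3$, $3t_it_j^2\pm3t_i^2t_j$, and $6t_it_jt_k$.
These are $\Delta(t_i,t_i)$, $\Delta(t_i,\pm t_j)$, and
$\Delta(t_i+t_j,t_k)-\Delta(t_i,t_k)-\Delta(t_j,t_k)$.
\end{proof}

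\noindent
Let $m=r+b-1$. In the next lemma, an index~$i$ is a \textsf{root} if $k_i=0$
and a \textsf{line} if $k_i=1$. The height of~$i$ is the height of~$\tau_i$.

\begin{lmm}\label{tau_lmm}
There exist $R\in\Z^+$, distinct $\tau_1,\ldots,\tau_m\in T$, and
$k_1,\ldots,k_m\in\{0,1,k_*\}$, with $k_i=k_*$ for some~$i$, such that
\begin{equation}\label{tau_e}
\sum_ik_i=2d^2,\qquad \sum_ik_i\tau_i=d(x-x'),\qquad
x^2+x'^2-\sum_ik_i\tau_i^2=H\al^2,
\end{equation}
and the following hold.
\begin{enumerate}[label=(T\arabic*),leftmargin=*]

\item\label{lines_it} There are four \textsf{outer lines}, with $\tau_i=\pm(R+1)\eta,\pm(R+2)\eta$,
three \textsf{inner lines}, with $\tau_i\in\Z\eta$ and heights in $[-R,R]$,
and a set~$S$ of $b+3$ further lines.

\item\label{roots_it} The heights of all roots lie in $[-R,R]$, and the sum of their
forms~$\tau_i$ lies in~$\Z\eta$.

\item\label{frames_it} There are sets $P_1,B,P_2,P_3$ of roots such that the forms~$\tau_i$
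indexed by~$B$ make up a box and those indexed by each~$P_j$ make up a frame.
All heights in each of these four sets exceed all heights in the next one.

\end{enumerate}
\end{lmm}

\begin{proof}
By~\eqref{Wall_e}, $H\al^2\equiv H^2\al=x+x'$ modulo~2.
Since $\sum\si_i^2\equiv\sum\si_i\equiv0$ modulo~2, the number~$N$ is even.
After appending a zero form if necessary, $n$ is also even.
We split each group of equal forms among the~$\si_i$ into pairs, with at most one left over,
and replace each pair $\si,\si$ by $\si\pm j\eta$.
With suitable $j=O(1)$, the resulting $n$~forms are distinct.
Their sum is unchanged, and \ref{Hess_it} holds with $N$ decreased by an even number of size~$O(1)$.
These forms are our first $n$~lines.\\

\noindent
All other indices of positive degree come in pairs, with equal degrees and forms~$\pm j\eta$.
The second condition in~\eqref{tau_e} then holds.
We take $l$~pairs of lines, where $b+12\le l<b+12+k_*$ and $k_*$ divides $d^2-n/2-l$,
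and $(d^2-n/2-l)/k_*$ pairs of degree~$k_*$.
This gives $O(d)$ pairs and the first condition in~\eqref{tau_e}.
Two pairs of lines are the outer ones.
We choose $R\in[d^2,2d^2]$ if $b\ge3$ and $R\in[d^3,2d^3]$ if $b=2$ so that they differ
from the first $n$~forms.
We reserve four more pairs of lines and give all remaining pairs distinct unused
positive values $j=O(d)$. These include the inner lines and~$S$.\\

\noindent
The last condition in~\eqref{tau_e} now reads
$$j_1^2+j_2^2+j_3^2+j_4^2=N'$$
for the values of the reserved pairs, with an integer $N'\ge N/4$.
By choosing the parity of the value~$j$ of one of the other pairs of lines, we make $N'$ odd.
By Jacobi's four-square formula, there are then at least~$8N'$ integer solutions.
Since an integer at most~$N'$ has $O(N'^{1/6})$ representations as a sum of two squares,
only $O(dN'^{2/3})$ solutions have a zero entry, two entries of equal absolute value,
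or an entry already in use.
Since $N'\ge d^5/4$, there is a solution with none of these defects.\\

\noindent
So far, $O(d)$ heights are in use, and so $[-R,R]$ contains ten consecutive unused ones.
We place $P_1,B,P_2,P_3$ there, using frames of the form
$\{j\eta,(j+1)\eta,j\eta+\xi_1,\ldots,j\eta+\xi_{b-2}\}$.
Fewer than $d^3$ roots remain to be chosen.
If $b=2$, there are enough unused heights in $[-R,R]$ for them.
If $b\ge3$, there are infinitely many elements of~$T$ of each height.
We then put all but one of the remaining roots at height~0 and choose the last one,
at an unused height, so that \ref{roots_it} holds.
\end{proof}

\noindent
Fix $y_1\in L\otimes\R$ at which the forms~$\tau_i$ take distinct values.
We renumber the indices so that
\begin{equation}\label{order_e}
\tau_1(y_0+ty_1)>\ldots>\tau_m(y_0+ty_1)
\end{equation}
for all small $t>0$. Greater heights thus come first.
Let $g_i=g$ for one index with $k_i=k_*$ and $g_i=0$ for all other indices. Define
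$$W=\Big\{w\in\Z^m\!:\sum_iw_i\wh\tau_i=0,~w_i=0~\forall\,i\in S\Big\}.$$
An element of~$W$ can be prescribed arbitrarily outside $S\cup P_j$ and is then uniquely
determined on~$P_j$. We single out the following elements.
\begin{enumerate}[label=$\bullet$,leftmargin=*]

\item For $\mu\in\Z\oplus T$, the element $u(\mu)$ is supported on $P_1\cup P_2$ and satisfies
$\sum_{i\in P_1}u(\mu)_i\wh\tau_i=\mu$.
Let $u^1,\ldots,u^b$ be these elements for a basis of $\Z\oplus T$.

\item The element $u^{b+1}$ equals~1 at every index outside $S\cup P_1$.

\item The element $u^{b+2}$ equals~1 at the outer lines of heights $\pm(R+2)$,
$-1$ at the other two outer lines, and 0~elsewhere.

\end{enumerate}

\begin{dfn}\label{adapted_dfn}
A chain~$\bC$ is \textsf{adapted} if
\begin{enumerate}[label=(A\arabic*),leftmargin=*]

\item\label{rel_it} $\sum_i\wh\tau_i\otimes C_i=(2d,x-x')\otimes h$;

\item\label{pair_it} $h\cdot C_i=k_i$ and $f_j\cdot C_i=u_i^j$ for all $i\in[m]$ and $j\in[b+2]$;

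\item\label{basis_it} $h$ and the classes~$C_i$ with $i\notin P_1$ form a basis for~$\La$;

\item\label{S_it} the classes $C_i$ with $i\in S$ are $\ell,\ell+f_1,\ldots,\ell+f_{b+2}$, where
$$\ell=f_0+e_{b+3}+(1-d/2)f_{b+3}.$$

\end{enumerate}
\end{dfn}

\begin{lmm}\label{adapted_lmm}
Adapted chains exist. If $\bC$ is adapted, every $C_i$ is primitive in $\La/\Z h$,
and the forms $x,x',\tau_1,\ldots,\tau_m$ define an isomorphism $L\lra L(\bC)$
taking $H$ to~$H_{\bC}$.
\end{lmm}

\begin{proof}
Let $\La'$ be the sum of $\Z f_{b+3}$ and the orthogonal complement of
$U_0\oplus\ldots\oplus U_{b+3}$.
The classes $h,\ell,f_1,\ldots,f_{b+2}$ span a summand of~$\La$ with complement
$$\Z f_0\oplus\Z e_1\oplus\ldots\oplus\Z e_{b+2}\oplus\La'.$$
Let $J$ consist of an element of~$B$, an inner line, an outer line, and~$P_2$.
The $b+3$ vectors $(k_i,u_i^1,\ldots,u_i^{b+2})$ with $i\in J$ form a basis for~$\Z^{b+3}$.
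Indeed, their matrix is block triangular for the order $u^{b+1},k,u^{b+2},(u^1,\ldots,u^b)$
of the coordinates, with unimodular diagonal blocks.
For $i\notin S\cup P_1$, set
$$C_i=k_if_0+\sum_{j=1}^{b+2}u_i^je_j+\lambda_i.$$
Here $\lambda_i=0$ for $i\in J$, and the other $r-2b-7$ classes~$\lambda_i$
form a basis for~$\La'$.
Define $C_i$ by~\ref{S_it} for $i\in S$ and then by~\ref{rel_it} for $i\in P_1$.
Thus, \ref{basis_it} holds, and so does~\ref{pair_it} for $i\notin P_1$.
Pairing~\ref{rel_it} with $h$ and~$f_j$ and using~\eqref{tau_e} and $u^j\in W$,
we obtain~\ref{pair_it} for $i\in P_1$.\\

\noindent
Suppose $\bC$ is adapted. For $i\notin P_1$, the class $C_i$ is primitive in $\La/\Z h$
by~\ref{basis_it}. For $i\in P_1$, we have $u(\wh\tau_i)_i=1$, and so $C_i$ has product~1 with
a combination of $f_1,\ldots,f_b\in h^{\perp}$.
By~\ref{basis_it}, the coordinates $x$ and $(\tau_i)_{i\in P_1}$ identify $\cK(\bC)$ with~$\Z^{b+1}$.
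Since $x(H)=1$ and $P_1$ indexes a frame, the homomorphism
$$L\oplus\Z\lra\cK(\bC),\qquad
(\al,t)\lra\big(x(\al)+td,\,x'(\al)-td,\,(\tau_i(\al)+t)_{i\in[m]}\big),$$
is an isomorphism. This implies the last claim.
\end{proof}

\noindent
For an adapted chain, we view $F_{\bC}$, $p_{\bC}$, and~$\fa_i$ as functions on~$L$.
By \eqref{Hess_e} and~\eqref{tau_e}, the differences $F_M-F_{\bC}$ and $p_M-p_{\bC}$
descend to $L/\Z H$. By Lemma~\ref{cong_lmm}, they satisfy~\eqref{Wall_e}.\\

\noindent
Let $u$ be an integer combination of $u^1,\ldots,u^{b+2}$, $f$ be the same combination of
$f_1,\ldots,f_{b+2}$, and $w\in W$.
The \textsf{$(u,w)$-move} replaces each $C_i$ by $C_i+w_if$.
It takes adapted chains to adapted chains, because $f$ is orthogonal to $h,f_1,\ldots,f_{b+2}$
and lies in the span of the classes indexed by~$S$, which do not change.
The move increases~$G_{ij}$ by $u_iw_j+w_iu_j$.
We denote the change in a quantity under the move by~$\de$.

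\begin{lmm}\label{move_lmm}
Suppose $u$ is supported on $I_1\cup I_2$, where all of $I_1$ precedes all of~$I_2$, and
$\sum_{i\in I_1}u_i\wh\tau_i=(\mu_0,\mu_1)$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]

\item\label{nested_it} If $w$ is supported strictly between $I_1$ and~$I_2$, then
$$\de F_{\bC}=3\mu_1\sum_iw_i\tau_i^2-\mu_0\sum_iw_i\tau_i^3,\qquad
\de p_{\bC}=0,\qquad \de\fa_i=w_i(\mu_0\tau_i-\mu_1).$$

\item\label{linked_it} If $w$ is supported on a set~$I$ strictly between $I_1$ and~$I_2$
and on indices after~$I_2$, then
$$\de p_{\bC}=4\sum_{i\in I}w_i(\mu_1-\mu_0\tau_i).$$

\end{enumerate}
In both cases, the squares~$C_i^2$ do not change.
\end{lmm}

\begin{proof}
The supports of $u$ and~$w$ are disjoint, and so $\de G_{ii}=0$.
The coefficient of~$G_{ij}$ with $j<i$ in \eqref{F_e}, \eqref{p_e}, and~\eqref{a_e}
is linear in~$\wh\tau_j$.
In case~\ref{nested_it}, the terms with $i\in I_2$ thus add up to zero because $w\in W$.
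The terms with $j\in I_1$ give the stated formulas.
In case~\ref{linked_it}, the terms with $i$ after~$I_2$ add up to zero because $u\in W$.
The terms with $j\in I_1$ and $i\in I$ contribute $\sum_{I}w_i(3\mu_1-\mu_0\tau_i)$.
Those with $j\in I$ and $i\in I_2$ contribute $\sum_{I}w_j(\mu_1-3\mu_0\tau_j)$.
\end{proof}

\noindent
We now start with any adapted chain and correct it in four steps.\\

\noindent
(1) {\it The genera.}
The $(u^{b+1},w)$-move increases $C_i^2$ by~$2w_i$ for each $i\notin S\cup P_1$,
and these entries of~$w$ are arbitrary.
Since $\La$ and~$d$ are even, we can thus arrange that
\begin{equation}\label{genus_e}
C_i^2=2g_i-2-(d-4)k_i
\end{equation}
for all such~$i$. For $i\in S$, this holds by~\ref{S_it}.
Next, let $u=u(\mu)$ with $\mu=\sum_{i\in P_1}\wh\tau_i$, so that $u=1$ on~$P_1$.
If $w$ is supported on $P_1\cup P_3$, the $(u,w)$-move increases $C_i^2$ by~$2w_i$ for $i\in P_1$
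and changes no other square.
We thus obtain~\eqref{genus_e} for all~$i$.
By Lemma~\ref{adapted_lmm}, every~$C_i$ is now admissible of genus~$g_i$.
By Lemma~\ref{move_lmm}, the remaining moves preserve this property.\\

\noindent
(2) {\it The Pontryagin class.}
By~\eqref{Wall_e}, $p_M-p_{\bC}=4\phi$ for some $\phi\in T$.
Choose $w\in W$ supported on $B\cup P_3$ with $\sum_{i\in B}w_i\tau_i=-\phi$.
By Lemma~\ref{move_lmm}\ref{linked_it}, the $(u(1,0),w)$-move gives $p_{\bC}=p_M$.
All remaining moves are as in Lemma~\ref{move_lmm}\ref{nested_it} and so preserve~$p_{\bC}$.\\

\noindent
(3) {\it The cup product.}
By~\eqref{Wall_e}, all values of $F_M-F_{\bC}$ are now divisible by~6.
By Lemma~\ref{box_lmm}\ref{cub_it}, there exists $w\in W$ supported on~$B$ with
$\sum w_i\tau_i^3=F_{\bC}-F_M$.
The $(u(1,0),w)$-move gives $F_{\bC}=F_M$.\\

\noindent
(4) {\it Positivity.}
For $A\in\Z^+$, let $w_i=-A$ at every root.
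Define $w$ at the three inner lines, and set it to zero at all remaining indices, so that
$$\sum_iw_i=\sum_iw_i\tau_i(y_0)=\sum_iw_i\tau_i(y_0)^2=0.$$
This Vandermonde system has a rational solution proportional to~$A$.
We take $A$ so divisible that all~$w_i$ are even integers.
By~\ref{roots_it}, $w\in W$.
The $(u^{b+2},w)$-move has $(\mu_0,\mu_1)=(0,\eta)$.
It thus increases $\fa_i(y_0)$ by~$A$ for every root~$i$.
For large~$A$, all these numbers become positive.\\

\noindent
This move also adds $3\eta\sum w_i\tau_i^2$ to~$F_{\bC}$, which we now undo.
The coefficient of~$\eta^2$ in $\sum w_i\tau_i^2$ vanishes, and so
$$\sum_iw_i\tau_i^2=2\sum_{l=1}^{b-2}\xi_l\psi_l\qquad\hbox{for some}~~\psi_l\in T.$$
By Lemma~\ref{box_lmm}\ref{quad_it}, there exist $w^l\in W$ supported on~$B$ with
$\sum_iw_i^l\tau_i^2=-2\eta\psi_l$.
The $(u(0,\xi_l),w^l)$-move adds $-6\eta\xi_l\psi_l$ to~$F_{\bC}$.
It does not change any of the numbers~$\fa_i(y_0)$, because $\xi_l(y_0)=0$.
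After these $b-2$ moves, we again have $F_{\bC}=F_M$.\\

\noindent
The resulting chain is adapted, consists of admissible classes of total genus~$g$,
and satisfies $F_{\bC}=F_M$ and $p_{\bC}=p_M$.
For small $t>0$, the point $y_0+ty_1$ satisfies~\eqref{order_e}, and
$\fa_i(y_0+ty_1)>0$ for every root~$i$.
The chain is therefore positive.
This completes the proof of Theorem~\ref{main_thm}.\qed

\end{document}
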